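\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\fq}{f_{\mathrm{quad}}}
\newcommand{\fe}{f_{\mathrm{ell}}}
\newcommand{\one}{\mathbf{1}}

\title[Sasaki-Einstein metrics on highly connected manifolds]{Infinitely many families of Sasaki-Einstein metrics on highly connected manifolds}
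\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which highly connected odd-dimensional manifolds with torsion-free homology that bound parallelizable manifolds are Sasaki-Einstein. In every dimension at least $5$ and for every smooth structure, the parity of a Betti number is the only obstruction. When it vanishes there are infinitely many families of such metrics, and from dimension $13$ on the families have unbounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

A Sasaki-Einstein metric on a closed manifold $M$ of dimension $2n-1$ is a Riemannian metric whose cone is K\"ahler and Ricci-flat. If the cone is only required to be K\"ahler, the metric is called Sasakian. A rich source of examples is given by links of weighted homogeneous hypersurface singularities. Such a link is $(n-2)$-connected and bounds a parallelizable manifold, so one would like to know which manifolds with these two properties are Sasaki-Einstein.

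For homotopy spheres the answer is known. After the work of Boyer, Galicki and Koll\'ar \cite{BGK05} and of Collins and Sz\'ekelyhidi \cite{CS19}, Liu, Sano and Tasin \cite[Theorem 1.1]{LST} found infinitely many families of Sasaki-Einstein metrics on every homotopy sphere in $bP_{2n}$, $n\ge3$. In dimension $5$, all connected sums of copies of $S^2\times S^3$ are Sasaki-Einstein (see \cite{Kol07}), and the links studied in \cite{CS19} give infinitely many families on each. In dimension $7$, Jeong, Kim, Park and Won \cite{JKPW} recently constructed, for each even $k>0$, a Sasaki-Einstein manifold \emph{homeomorphic} to $\#k(S^3\times S^4)$, and they asked which smooth structures occur. In arbitrary dimension, Sasakian metrics of positive Ricci curvature on many such connected sums were obtained in \cite{BG06}. For recent work on rational homology spheres, see \cite{CL26}.

In this paper we settle the problem for all manifolds with torsion-free homology.

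\begin{thm}\label{thm:main}
Let $n\ge3$. Let $M$ be a closed $(n-2)$-connected $(2n-1)$-manifold which has torsion-free homology and bounds a parallelizable manifold. The following are equivalent.
\begin{enumerate}
\item $M$ admits a Sasakian metric.
\item Either $n$ is odd or $b_{n-1}(M)$ is even.
\item $M$ admits Sasaki-Einstein metrics in infinitely many connected components of its moduli space of Einstein metrics.
\end{enumerate}
\end{thm}

Explicitly, put $M_k:=\#k(S^{n-1}\times S^n)$, with $M_0=S^{2n-1}$. The manifolds in the theorem are $\Sigma\#M_k$ with $\Sigma\in bP_{2n}$ and, for odd $n$, also $T_1S^n\#M_{k-1}$, where $T_1S^n$ is the unit tangent bundle. The theorem of Liu, Sano and Tasin is the case $k=0$. The implication (1)$\Rightarrow$(2) is the classical obstruction of \cite{Fjt66,BlG67}, and our contribution is (2)$\Rightarrow$(3).

In dimension $7$ the assumption on bounding can be dropped. This answers the second question in the introduction of \cite{JKPW}.

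\begin{cor}\label{cor:seven}
A closed $2$-connected $7$-manifold with torsion-free homology is Sasaki-Einstein if and only if it is diffeomorphic to $\Sigma\#k(S^3\times S^4)$ with $k$ even and $\Sigma$ any of the $28$ homotopy $7$-spheres. Each of these manifolds carries infinitely many families of Sasaki-Einstein metrics.
\end{cor}

We outline the proof. Write $f\oplus g$ for the sum of two polynomials in disjoint sets of variables. Our singularities are obtained by adding plane curve singularities to one of
\[
\fq:=x_0^2+x_1^2,\qquad \fe:=x_0^2+x_1^3+x_2^6 .
\]
The number of branches of the first curve determines the Betti number, and the other curves only raise the dimension. The Brieskorn-Pham polynomials $\fe\oplus(x^{6j+1}+y^{6j+1})$ are one of the four series used in \cite{JKPW}. Since our polynomials are usually not of Brieskorn-Pham type, the criterion \cite[Theorem 1.4]{LST} does not apply. We replace it by the following one, in which $g$ is arbitrary. Weights are always normalized so that the polynomial has degree $1$.

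\begin{thm}\label{thm:kstab}
Let $e_0\le\dots\le e_l$ be integers $\ge2$ with $\sum 1/e_i=1$. Let $g(z_1,\dots,z_m)$ be a weighted homogeneous polynomial with an isolated critical point at the origin and weights $q_1\le\dots\le q_m<1$. Put $n=l+m$, and assume that $n\geq 3$ and
\begin{equation}\label{eq:criterion}
\bigl(1+(e_l-1)q_1\bigr)(q_1+\dots+q_m)<nq_1 .
\end{equation}
Then $(x_0^{e_0}+\dots+x_l^{e_l}+g=0)$ is a K-polystable Fano cone, and its link admits a Sasaki-Einstein metric.
\end{thm}

It remains to control the smooth structure. For odd $n$ we compute an Arf invariant as the parity of a theta characteristic. For even $n$ we need the signature of the Milnor fiber modulo $8|bP_{2n}|$. We first realize every residue by singularities that need not be K-semistable. Then we let the exponents grow linearly in a parameter $t$ until \eqref{eq:criterion} holds. As in \cite{LST}, the residue is preserved because the signature is a quasi-polynomial in $t$, including at $t=0$. We deduce this from a general statement.

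\begin{thm}\label{thm:qpoly}
Let $\Pi\subset\bR^m$ be a rational polytope of dimension $m$. Let $C(t)$ be an $m\times m$ matrix over $\bQ[t]$ with $\det C(t)\ne0$ for all real $t>0$. Then $t\mapsto\#(C(t)\Pi\cap\bZ^m)$ is a quasi-polynomial on all of $\bZ_{\ge0}$.
\end{thm}

For $t\gg0$ this is due to Chen, Li and Sam \cite{CLS12}. Taking $\Pi$ to be the standard simplex and $C(t)$ diagonal proves \cite[Conjecture 3.8]{LST}.

In Section \ref{s:moduli} we deform our singularities and obtain the following.

\begin{thm}\label{thm:moduli}
Let $M$ satisfy the conditions of Theorem \ref{thm:main}. If $n\ge7$, or if $M$ is the Kervaire $9$-sphere, then $M$ carries families of Sasaki-Einstein metrics of arbitrarily large dimension.
\end{thm}

This includes all exotic Kervaire spheres, which were left open in \cite[Remark 4.3]{LST}. Together with \cite[Corollary 1.5]{LST}, it shows that the dimension is unbounded on every sphere in $bP_{2n}$ with $n\ge5$. We do not decide this question for $S^5$ or for homotopy $7$-spheres, and our method says nothing about homotopy spheres outside $bP_{2n}$.

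\section{Weighted homogeneous singularities}

\subsection{Topological background}\label{ss:top}
Let $f\in\bC[z_1,\dots,z_m]$ be weighted homogeneous, with weights $q_i$ and an isolated critical point at the origin. Let $L(f)$ be its link, and let $\Lambda(f)=\widetilde H_{m-1}(f^{-1}(1);\bZ)$ be its Milnor lattice, of rank $\mu(f)=\prod(1/q_i-1)$. The monodromy $h_f$ is induced by $z_i\mapsto e^{2\pi\sqrt{-1}q_i}z_i$, and it preserves the unimodular Seifert form $\theta_f$. Put
\[
H(f):=\operatorname{coker}(h_f-1).
\]
We use the following standard facts \cite{Mil68,AGV88}.

\begin{itemize}
\item $H(f)$ is isomorphic to the cokernel of the intersection form. If $m=n+1\ge3$, then $H(f)\cong H_{n-1}(L(f);\bZ)$. For a plane curve with $r$ branches $H(f)\cong\bZ^{r-1}$, and $H(z^a)\cong\bZ/a$.
\item $\Lambda(f\oplus g)=\Lambda(f)\otimes\Lambda(g)$, with $h_{f\oplus g}=h_f\otimes h_g$ and $\theta_{f\oplus g}=\pm\theta_f\otimes\theta_g$.
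\item The spectrum $\Sp(f)$ is the multiset of rational numbers defined by
\begin{equation}\label{eq:spec}
\sum_{\alpha\in\Sp(f)}T^\alpha=\prod_{i=1}^m\frac{T^{q_i}-T}{1-T^{q_i}} .
\end{equation}
It is contained in $(0,m)$ and symmetric under $\alpha\mapsto m-\alpha$. The eigenvalues of $h_f$ are the numbers $e^{2\pi\sqrt{-1}\alpha}$. For odd $m$, the signature of the Milnor fiber is \cite{Ste77}
\begin{equation}\label{eq:sign}
\tau(f)=\sum_{\alpha\in\Sp(f)}\sgn\sin(\pi\alpha).
\end{equation}
\end{itemize}

We have $\Lambda(\fq)=\bZ$ with trivial monodromy. The monodromy of $\fe$ has order $6$, and $H(\fe)\cong\bZ^2$ because $L(\fe)$ is a circle bundle of Euler number $-1$ over a torus.

\begin{lem}\label{lem:coprime}
If $h_f$ and $h_g$ have coprime orders, then $H(f\oplus g)\cong H(f)\otimes H(g)$.
\end{lem}

\begin{proof}
The group generated by $h_f\otimes h_g$ contains $h_f\otimes1$ and $1\otimes h_g$. Take coinvariants.
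\end{proof}

For even $m$, let $\psi_f(x)=\theta_f(x,x)\bmod2$. This quadratic form on $\Lambda(f)/2$ refines the intersection form. It is the only refinement equal to $1$ on all vanishing cycles, since these generate $\Lambda(f)$. If $H(f)\cong\bZ^k$, the radical has dimension $k$, and so
\begin{equation}\label{eq:gauss}
\sum_{x\in\Lambda(f)/2}(-1)^{\psi_f(x)}=\chi(f)\,2^{(\mu(f)+k)/2},\qquad \chi(f)\in\{1,-1,0\}.
\end{equation}
Here $\chi(f)=0$ if $\psi_f$ is nonzero on the radical, and $\chi(f)=(-1)^{\operatorname{Arf}(\psi_f)}$ otherwise.

\subsection{Diffeomorphism types of links}
Recall from \cite{KM63} that $bP_{2n}$ is cyclic. For even $n$, a generator $\Sigma_1$ bounds a parallelizable manifold of signature $8$. For odd $n$, the group is generated by the Kervaire sphere $\Sigma_K$ and has order at most $2$. The next statement is a well-known consequence of \cite{Wal62}.

\begin{prop}\label{prop:types}
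Let $M$ be as in Theorem \ref{thm:main}, with $b_{n-1}(M)=k$.
\begin{enumerate}
\item If $n$ is even, then $M\cong\Sigma\#M_k$ for some $\Sigma\in bP_{2n}$. If $M=L(f)$, one can take $\Sigma=\frac{\tau(f)}8\Sigma_1$.
\item If $n$ is odd, then $M$ is diffeomorphic to $M_k$, to $\Sigma_K\#M_k$, or (when $k\ge1$) to $T_1S^n\#M_{k-1}$. If $M=L(f)$, these occur for $\chi(f)=1$, $-1$ and $0$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
After framed surgery, $M$ bounds an $(n-1)$-connected parallelizable manifold $W$. For a link we take the Milnor fiber. By \cite{Wal62}, $W$ is a handlebody determined by its intersection form and by the normal bundles of embedded $n$-spheres, and orthogonal sums correspond to boundary connected sums. The normal bundles are stably trivial, hence multiples of $TS^n$. For even $n$ they are determined by the intersection form. For odd $n\ne3,7$ they are given by a quadratic refinement $\psi$ of it. For a Milnor fiber $\psi=\psi_f$, since vanishing cycles have normal bundle $TS^n$. For $n=3,7$ they are trivial, and the three manifolds in (2) coincide.

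The cokernel of the intersection form is $H_{n-1}(M)=\bZ^k$. So the form is the sum of a unimodular form and a radical of rank $k$. The unimodular summand contributes the element of $bP_{2n}$ given by its signature or its Arf invariant. A basis vector of the radical contributes $S^{n-1}\times S^n$ if its normal bundle is trivial, and $T_1S^n$ otherwise. If $\psi$ is nonzero on the radical, choose a basis of the radical with exactly one vector $\rho$ such that $\psi(\rho)=1$. Adding $\rho$ to suitable members of a symplectic basis makes the Arf invariant of the unimodular summand zero.
\end{proof}

\subsection{Plane curves}
For $c\ge1$, coprime $u,v\ge1$ and $\epsilon,\epsilon'\in\{0,1\}$, we consider the curves
\begin{equation}\label{eq:curve}
g=x^{\epsilon}y^{\epsilon'}(x^{cv}+y^{cu}),\qquad d:=cuv+\epsilon u+\epsilon'v,\qquad
C_g:=\begin{pmatrix}cv+\epsilon&\epsilon\\ \epsilon'&cu+\epsilon'\end{pmatrix},
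\end{equation}
whenever they are singular at the origin. The weights are $u/d$ and $v/d$, so $h_g^d=1$. There are $r=c+\epsilon+\epsilon'$ branches. The columns of $C_g$ are the exponents of the two monomials, and $\det C_g=cd$.

\begin{lem}\label{lem:spec}
The spectral numbers of $g$ less than $1$ are the numbers $(iu+jv)/d<1$ with $i,j\ge1$. The whole spectrum consists of $\epsilon+\epsilon'$ copies of $1$, together with the numbers $X+Y$ for all $(X,Y)\in(0,1)^2$ with $C_g\binom XY\in\bZ^2$.
\end{lem}

\begin{proof}
The first statement follows by expanding \eqref{eq:spec}. If $\binom ij=C_g\binom XY$, then $X+Y=(iu+jv)/d$. Positive integers $i,j$ with $iu+jv<d$ satisfy $i<cv+\epsilon$ and $j<cu+\epsilon'$. Hence such pairs are exactly the interior lattice points of the triangle spanned by $0$ and the columns of $C_g$. This proves the second statement below $1$, and by symmetry above $1$. Finally, $1$ has multiplicity $\operatorname{rk}H(g)=r-1$ in $\Sp(g)$, and the open segment between the two columns contains $c-1$ lattice points.
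\end{proof}

The two-branched curve $y^p+yz^a$, with $p,a>1$ and $\gcd(p-1,a)=1$, is of the form \eqref{eq:curve}. It has $d=pa$, $\mu=p(a-1)+1$ and matrix $\left(\begin{smallmatrix}p&1\\0&a\end{smallmatrix}\right)$. For $(X,Y)$ as in Lemma \ref{lem:spec} we have $p(X+Y)\equiv(p-1)Y\not\equiv0 \pmod \bZ$. Therefore
\begin{equation}\label{eq:rankone}
\text{$h^p$ has order dividing $a$, and }\ker(h^p-1)=\ker(h-1)\text{ has rank }1 .
\end{equation}
We use these curves to raise the dimension without changing the homology.

\begin{lem}\label{lem:raise}
Let $p,a_2,\dots,a_s>1$ be pairwise coprime, with $\gcd(p-1,a_i)=1$ for all $i$. Put
\begin{equation}\label{eq:G}
G:=g_2\oplus\dots\oplus g_s,\qquad g_i:=y_i^p+y_iz_i^{a_i}.
\end{equation}
Suppose that the order of $h_f$ is prime to $pa_2\cdots a_s$.
\begin{enumerate}
\item $H(f\oplus G)\cong H(f)$.
\item If $f$ has an even number of variables, $H(f)$ is torsion-free, and all $a_i$ are primes congruent to $1$ modulo $8$, then $\chi(f\oplus G)=\chi(f)$.
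\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:coprime} it suffices to show $H(G)\cong\bZ$, and we check this after localizing at a prime $\ell$. As the $a_i$ are pairwise coprime, the group generated by $h_G$ contains the operator $h_{g_i}^p$ acting on the $i$-th tensor factor alone. If $\ell\nmid a_i$, then by \eqref{eq:rankone} the coinvariants of $h_{g_i}^p$ on $\Lambda(g_i)_{(\ell)}$ are $\bZ_{(\ell)}$, with trivial monodromy. This holds for all $i$ except possibly one index $i_0$. Thus $H(G)_{(\ell)}\cong H(g_{i_0})_{(\ell)}\cong\bZ_{(\ell)}$.

(2) We add the curves one at a time. By (1), all partial sums have the same group $H\cong\bZ^k$. Let $f'$ be a partial sum and $g=y^p+yz^a$ the next curve. Since $a$ is odd, $\Lambda(g)/2$ is the direct sum of the fixed space of $h_g^p$ and the image of $h_g^p-1$, and the two summands are orthogonal for $\theta_g$. By \eqref{eq:rankone} the fixed space is spanned by one vector $\rho$. Unimodularity gives $\theta_g(\rho,\rho)=1$ modulo $2$.

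Hence the fixed space of $1\otimes h_g^p$ on $\Lambda(f'\oplus g)/2$ is isomorphic to $(\Lambda(f')/2,\psi_{f'})$ as a quadratic space. All other orbits have $a$ elements, so the sums \eqref{eq:gauss} for $f'\oplus g$ and $f'$ are congruent modulo $a$. This gives
\[
\chi(f'\oplus g)\,\bigl(2^{(a-1)/2}\bigr)^{p\mu(f')}\equiv\chi(f')\pmod a .
\]
We conclude because $2$ is a square modulo $a$.
\end{proof}

\subsection{K-stability}
For a log Fano pair $(X,\Delta)$ and a prime divisor $E$ over $X$, let $A_{X,\Delta}(E)$ be the log discrepancy. For an ample $\bQ$-divisor $D$ put
\[
S(D;E)=\frac1{\operatorname{vol}(D)}\int_0^\infty\operatorname{vol}(D-tE)\,dt ,
\]
which is homogeneous of degree one in $D$. Let $\delta$ be the infimum over $E$ of the ratio $A_{X,\Delta}(E)/S(-K_X-\Delta;E)$. We need the following results.
\begin{itemize}
\item The pair is K-semistable if and only if $\delta\ge1$. If $\delta>1$, it is K-stable and has finite automorphism group \cite{Fuj19,Li17,BJ20,BX19}.
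\item A toric log Fano pair whose anticanonical polytope has barycenter $0$ is K-polystable \cite{BB13,Ber16}.
\item K-polystability is preserved under crepant Galois covers of log Fano pairs (\cite[Theorem 1.2]{LZ22}, \cite[Corollary 4.13]{Zhu21}).
\item A quasi-regular Fano cone with an isolated singularity is K-polystable if and only if its log Fano quotient by $\bC^*$ is. In that case its link is Sasaki-Einstein (\cite{CS19}; see \cite[Theorem 2.6]{LST}).
\end{itemize}

As in \cite{LST}, we pass to a Galois quotient. There we interpolate between several toric pairs and one log canonical pair.

\begin{proof}[Proof of Theorem \ref{thm:kstab}]
Let $Y$ be the cone in the statement, and put $Q=\sum q_j$. The functions $X_i=x_i^{e_i}$ identify the quotient of $Y$ by $\prod\bZ/e_i$ with
\[
W=(X_0+\dots+X_l+g(z)=0)\cong\bC^n ,
\]
where each $X_i$ has weight $1$. Let $\bP=(W\setminus\{0\})/\bC^*$, and let $B$ be the branch divisor of this quotient. For a homogeneous function $y$ on $W$, let $D_y$ be the $\bQ$-divisor on $\bP$ which pulls back to $\operatorname{div}(y)$. There is an ample $\bQ$-divisor $D$ with $D_y\sim_\bQ(\deg y)D$ for all $y$, and $-(K_\bP+B)\sim_\bQ(l+Q)D$. Put
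\[
\Delta=\sum_{i=0}^l\Bigl(1-\frac1{e_i}\Bigr)D_{X_i},\qquad\text{so that}\qquad -(K_\bP+B+\Delta)\sim_\bQ QD .
\]
By the ramification formula, the log quotient of $Y$ by $\bC^*$ is a crepant Galois cover of $(\bP,B+\Delta)$. It is therefore enough to show that this pair is klt with $\delta>1$.

Fix a prime divisor $E$ over $\bP$ and write
\[
\nu_i=\ord_ED_{X_i},\qquad \nu=\ord_E\Delta,\qquad A=A_{\bP,B}(E),\qquad S=S(D;E).
\]
The divisor $(X_0\cdots X_l=0)$ has simple normal crossings on $W\setminus\{0\}$. Indeed, any $l$ of the $X_i$ are part of a coordinate system, and at a point where all $X_i$ vanish we have $z\ne0$ and so $dg\ne0$. Hence $(\bP,B+\sum D_{X_i})$ is log canonical, that is, $A\ge\sum\nu_i$. It follows that $(\bP,B+\Delta)$ is klt and that $A-\nu\ge\sum\nu_i/e_i$. Thus
\begin{equation}\label{eq:lc}
\nu=\sum_i(e_i-1)\frac{\nu_i}{e_i}\le(e_l-1)(A-\nu).
\end{equation}

Now fix an index $i_0$. The $n$ functions $X_i$ $(i\ne i_0)$ and $z_j$ are coordinates on $W$, and they make $\bP$ a toric variety. With $y$ running over these coordinates, consider the effective divisor $\Gamma=\sum_y(1-q_1/\deg y)D_y$. Then
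\[
-(K_\bP+B+\Gamma)=\sum_y\frac{q_1}{\deg y}D_y\sim_\bQ nq_1D .
\]
The polytope of this divisor is the simplex $\{(w_y)\in\bR^n\mid\sum w_y\deg y=0,\ w_y\ge-q_1/\deg y\}$, whose barycenter is $0$. So $(\bP,B+\Gamma)$ is K-semistable, and
\[
A-(1-q_1)\sum_{i\ne i_0}\nu_i\ \ge\ A-\ord_E\Gamma\ \ge\ nq_1S .
\]
Multiply by $1/e_{i_0}$ and sum over $i_0$. Since $\sum1/e_i=1$, we get $A-(1-q_1)\nu\ge nq_1S$. Together with \eqref{eq:lc} this gives $(1+(e_l-1)q_1)(A-\nu)\ge nq_1S$. Hence, by \eqref{eq:criterion},
\[
\delta(\bP,B+\Delta)\ge\frac{nq_1}{(1+(e_l-1)q_1)\,Q}>1 .\qedhere
\]
\end{proof}

\subsection{Volumes}
Consider a sequence of polynomials $f\oplus g^{(j)}$ in $n+1$ variables, with $f=\fq$ or $f=\fe$. We call it \emph{balanced} if the weights of $g^{(j)}$ tend to $0$ and the ratio of the largest to the smallest of them has upper limit less than $n/(n-1)$.

\begin{cor}\label{cor:balanced}
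If all links in a balanced sequence are diffeomorphic to $M$, then $M$ satisfies condition (3) of Theorem \ref{thm:main}.
\end{cor}

\begin{proof}
Since $m\le n-1$, inequality \eqref{eq:criterion} holds for $j\gg0$. By the volume formula for weighted homogeneous links (\cite{GMSY07}; see \cite[Theorem 2.11, Example 2.12]{LST}), the resulting metrics satisfy
\[
\frac{\Vol(L)}{\Vol(S^{2n-1})}=\frac{(q_1+\dots+q_m)^n\,e_0\cdots e_l}{n^n\,q_1\cdots q_m}\le q_1^{\,l}\,e_0\cdots e_l\longrightarrow0 .
\]
They all have Einstein constant $2n-2$. With this normalization the volume is locally constant on the moduli space of Einstein metrics \cite[Corollary 12.52]{Bes87}.
\end{proof}

\section{Infinite sequences of K-polystable Fano cones}\label{s:infinite}

We construct a balanced sequence for every manifold in Proposition \ref{prop:types} that satisfies the parity condition. The summand $G$ from \eqref{eq:G} is understood to be absent when $s=1$.

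\subsection{Dimension $4s+1$}\label{ss:odd}
Let $n=2s+1$ with $s\ge1$. We begin with the invariant $\chi$ of a plane curve.

\begin{lem}\label{lem:arf}
Let $g$ be the curve \eqref{eq:curve} with $\epsilon'=0$, $u\geq 2$ and $v=u+1$.
\begin{enumerate}
\item If $\epsilon=1$ and $u$ is odd, then $\chi(g)=0$.
\item If $c$ is odd and $u\equiv2\pmod4$, then $\chi(g)=\pm1$, and the sign changes when $u$ is replaced by $u+4$.
\end{enumerate}
\end{lem}

\begin{proof}
On the Milnor fiber $\cF=(g=1)$ the form $\omega=dx/g_y=-dy/g_x$ is holomorphic and has no zeros. Sending a simple closed curve to $1$ plus its winding number with respect to $\omega$ defines a quadratic refinement of the intersection form \cite{Joh80}. Vanishing cycles have winding number $0$, so this refinement is $\psi_g$.

The smooth compactification $\overline\cF$ has one point at infinity for each branch of $g$. At the $c$ points $P_1,\dots,P_c$ given by the factors of $x^{cv}+y^{cu}$, the functions $x,y$ have poles of orders $u,v$, and $\omega$ has order $d-u-v-1$. If $\epsilon=1$ there is one more point $P_0$. There $1/y$ is a local parameter, $x$ vanishes to order $cu$, and $\omega$ has order $cu-2$. Small loops around these points generate the radical, and the value of $\psi_g$ on such a loop is the order of $\omega$ modulo $2$. In case (1), $d-u-v-1=cuv-v-1$ is odd, so $\chi(g)=0$.

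In case (2) all these orders are even. Then $\Theta=\frac12\operatorname{div}\omega$ is a theta characteristic on $\overline\cF$, and $\chi(g)=(-1)^{h^0(\Theta)}$ (\cite{Ati71,Joh80}; see \cite[Section 3]{KZ03}). Give $x,y$ the degrees $u,v$ and put $\kappa=(d-u-v-1)/2<d$. We claim that $H^0(\Theta)$ is the space of polynomials of degree at most $\kappa$.

Such a polynomial has a pole of order at most $\kappa$ at $P_1,\dots,P_c$. If $\epsilon=1$, its pole at $P_0$ has order at most $\kappa/v<cu/2$. So it is a section. Conversely, a nonzero section is regular on $\cF$, so it is given by a polynomial whose leading form is not divisible by $g$. Let $j$ be the degree of this form, and choose a branch of $g$ on which it does not vanish. For $P_1,\dots,P_c$ this gives a pole of order $j$, and so $j\le\kappa$. For $P_0$ it gives a pole of order $j/v$, and so $j\le v(cu-2)/2\le\kappa$. The claim follows.

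Thus $h^0(\Theta)$ is the number of pairs of odd positive integers $(i,j)$ with $iu+jv<d$. After replacing $j$ by $cu-j$, the conditions become $0<j<cu$ and $i<\epsilon+j+j/u$. With $w=cu/2$ we obtain
\[
h^0(\Theta)=\sum_{\substack{0<j<cu\\ j\text{ odd}}}\left(\frac{j+1}2+\Bigl\lfloor\frac{\epsilon u+j}{2u}\Bigr\rfloor\right)
=\binom{w+1}2+\frac u2\sum_{i=0}^{c-1}\Bigl\lfloor\frac{i+\epsilon}2\Bigr\rfloor .
\]
Replacing $u$ by $u+4$ preserves the parity of the second term. It changes the first term by the odd number $c(2w+2c+1)$.
\end{proof}

\begin{prop}\label{prop:odd}
For odd $n$, each manifold in Proposition \ref{prop:types}(2) is the link of all members of a balanced sequence of the form $\fq\oplus g\oplus G$.
\end{prop}

\begin{proof}
Fix $k\geq0$ and $\chi\in\{1,-1,0\}$, with $\chi\ne0$ if $k=0$. If $\chi=0$, take $c=k$ and $\epsilon=1$. Otherwise let $c$ be the odd one of $k$ and $k+1$, and put $\epsilon=k+1-c$. By Lemma \ref{lem:arf} there are arbitrarily large $u$ for which $g=x^\epsilon(x^{c(u+1)}+y^{cu})$ has $H(g)\cong\bZ^k$ and $\chi(g)=\chi$.

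Put $U=c(u+1)+1$. No prime factor of $d$ exceeds $U$. For large $u$, the prime number theorem in arithmetic progressions provides distinct primes $p,a_2,\dots,a_s\equiv1\pmod8$ between $U$ and $(1+\frac1{2n})U$. Since $p-1$ is even and less than $2a_i$, it is prime to $a_i$. By Lemma \ref{lem:raise}, $F=\fq\oplus g\oplus G$ has $H(F)\cong\bZ^k$ and $\chi(F)=\chi$. Both weights of $g$ are asymptotic to $1/U$, and the weights of $G$ are $1/p$ and $(p-1)/(pa_i)$. So the sequence is balanced as $u\to\infty$.
\end{proof}

\subsection{Dimension $4s+3$}\label{ss:even}
Let $n=2s+2$ with $s\ge1$, and put $N=|bP_{2n}|$. By \cite{KM63}, the odd part of $N$ is the product of $2^{n-1}-1$ and the odd part of the numerator of $B_n/n$, where $B_2=\frac16,B_4=-\frac1{30},\dots$ are the Bernoulli numbers. As $n-1$ is odd, the first factor is prime to $3$ and $5$. By the congruences of von Staudt and Kummer, only irregular primes divide the second. Hence
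\[
\gcd(N,15)=1 .
\]

\subsubsection{Realizing all signatures}
Let $g$ be a curve \eqref{eq:curve} with $\gcd(d,6)=1$, and put $\Phi(g)=\tau(\fe\oplus g)/8$. The spectrum of $\fe$ consists of $1$, $2$, and the numbers $1+\nu/6$ for $1\le\nu\le5$ with multiplicities $(w_1,\dots,w_5)=(1,2,2,2,1)$. In \eqref{eq:sign} the contributions of $1$ and $2$ cancel. Let
\[
P_\nu=\#\{(i,j)\in\bZ_{>0}^2\mid iu+jv<\nu d/6\}.
\]
By Lemma \ref{lem:spec} and the symmetry of $\Sp(g)$, each copy of $1+\nu/6$ contributes $\mu(g)-2P_\nu-2P_{6-\nu}$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(g)=\mu(g)-\frac12\sum_{\nu=1}^5w_\nu P_\nu .
\end{equation}
We will use that $\sum w_\nu\nu=24$ and $\sum w_\nu\nu^2=84$.

\begin{lem}\label{lem:step}
Put $A=cu+\epsilon'$ and $\eta=\gcd(A,6)$. Replacing $v$ by $v+6u/\eta$ preserves $\gcd(u,v)=1$ and the class of $d$ modulo $6$, and it increases $\Phi$ by
\[
I(A):=\frac{5A^2+\eta-6}{2\eta}.
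\]
The same holds with the roles of $x$ and $y$ exchanged.
\end{lem}

\begin{proof}
We have $d=Av+\epsilon u$, which gives the first assertion. Moreover
\[
\mu(g)=A(A-1)\frac vu+\epsilon A+(\epsilon-1)(A-1),\qquad
P_\nu=\sum_{1\le j\le\nu A/6}\Bigl\lfloor\frac{\nu\epsilon}6+\Bigl(\frac{\nu A}6-j\Bigr)\frac vu\Bigr\rfloor .
\]
So $\mu(g)$ increases by $6A(A-1)/\eta$. The $j$-th term of $P_\nu$ increases by the integer $(\nu A-6j)/\eta$. Writing $z_\nu=\nu A/6$ and $\{z\}$ for the fractional part, $P_\nu$ increases by
\[
\frac6\eta\sum_{1\le j\le z_\nu}(z_\nu-j)=\frac3\eta\bigl(z_\nu^2-z_\nu+\{z_\nu\}(1-\{z_\nu\})\bigr).
\]
For $\eta=1,2,3,6$ the sum $\sum w_\nu\{z_\nu\}(1-\{z_\nu\})$ equals $\frac53,\frac43,1,0$ respectively, that is, $(6-\eta)/3$. Now substitute in \eqref{eq:Phi}.
\end{proof}

\begin{prop}\label{prop:residues}
For all $r\ge2$ and $b\in\bZ$ there is a curve \eqref{eq:curve} with $r$ branches, $\gcd(d,6)=1$ and $\Phi(g)\equiv b\pmod N$.
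\end{prop}

\begin{proof}
Let $N'$ be the odd part of $N$. In the first two cases we find a curve with $I(A)$ prime to $N$. Iterating Lemma \ref{lem:step} then gives every residue.

\emph{Case 1: $r$ is odd.} Take $\epsilon=\epsilon'=1$, $c=r-2$ and $v=1$. Let $u$ be a multiple of $3N'$ with $cu\equiv3\pmod4$. Then $A\equiv4\pmod{12}$, and $d=A+u$ is prime to $6$. The number $I(A)=5(A/2)^2-1$ is odd, and $4I(A)\equiv1\pmod{N'}$.

\emph{Case 2: $r\equiv0,4\pmod6$.} Take $\epsilon=\epsilon'=1$, $c=r-2$ and $v=1$. Let $u$ be a multiple of $2N'$ with $cu\equiv2\pmod3$. Then $A\equiv3\pmod6$, and $d=A+u$ is prime to $6$. The number $I(A)=(5A^2-3)/6$ is odd, and $6I(A)\equiv2\pmod{N'}$.

\emph{Case 3: $r\equiv2\pmod6$.} Take $\epsilon=1$, $\epsilon'=0$, $c=r-1$ and $v=6$, and let $u$ be prime to $6$. Then $d=u(6c+1)$ is prime to $6$. Write $\Phi(c,u)$ for $\Phi(g)$. We have
\[
\mu(g)=c\bigl(u(6c+1)-6\bigr),\qquad P_\nu=\sum_{i=0}^{\nu c-1}\Bigl\lfloor\frac{u(\nu+6i)}{36}\Bigr\rfloor .
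\]
For $c=1$ the following four values of $u$ give all residues of $\Phi$ modulo $4$.
\[
\begin{array}{r|r|rrrrr|r}
u&\mu&P_1&P_2&P_3&P_4&P_5&\Phi(1,u)\\ \hline
5&29&0&1&3&6&10&14\\
7&43&0&1&3&8&14&24\\
17&113&0&3&12&22&38&57\\
19&127&0&5&12&26&42&63
\end{array}
\]
When $c$ increases by $6$, the Milnor number increases by $72uc+222u-36$, and $P_\nu$ acquires $6\nu$ new terms. Summing them six at a time with the identity $\sum_{j=0}^5\lfloor z+uj/6\rfloor=\lfloor6z\rfloor+\frac52(u-1)$, we see that $P_\nu$ increases by
\[
u\nu^2c+3u\nu(\nu-1)+\nu\lfloor u\nu/6\rfloor+\tfrac52\nu(u-1).
\]
If $u\equiv\pm1\pmod6$, then $\frac12\sum w_\nu\nu\lfloor u\nu/6\rfloor=7u-6\mp1$, and so
\[
\Phi(c+6,u)-\Phi(c,u)=30uc+95u\pm1 .
\]
For odd $c$ and $u\equiv5,7\pmod{12}$ this is divisible by $4$. Since $c\equiv1\pmod 6$, one of the four values $u_0$ in the table satisfies $\Phi(c,u_0)\equiv b\pmod4$.

By Lemma \ref{lem:step} with $x$ and $y$ exchanged, adding $36$ to $u$ increases $\Phi$ by $I(6c+1)=\frac52((6c+1)^2-1)$, which is divisible by $4$. Choose $u\equiv u_0\pmod{36}$ with $N'\mid u$ and $cu\equiv\pm3\pmod8$. Then $\Phi(c,u)\equiv b\pmod4$. For $A=cu$ we have $I(A)=\frac52(A^2-1)\equiv4\pmod8$ and $2I(A)\equiv-5\pmod{N'}$. So $\gcd(I(A),N)$ divides $4$, and adding a suitable multiple of $6u$ to $v$ gives $\Phi\equiv b\pmod N$.
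\end{proof}

\subsubsection{Balancing the weights}

\begin{prop}\label{prop:even}
Let $n$ and $k\geq 0$ be even and let $b\in\bZ$. There is a balanced sequence of polynomials $F$, of the form $F'\oplus G$, with $H(F)\cong\bZ^k$ and $\tau(F)\equiv8b\pmod{8N}$.
\end{prop}

\begin{proof}
Suppose first that $k>0$. By Proposition \ref{prop:residues} there is a curve with data $(c,\epsilon,\epsilon',u_0,v_0)$ which has $k/2+1$ branches, $\gcd(d,6)=1$ and $\Phi\equiv(-1)^{s-1}b\pmod N$. Keeping $c,\epsilon,\epsilon'$ fixed, put
\[
u=u_0+\beta t,\qquad v=v_0+\beta't,\qquad p=1+\gamma_1t,\qquad a_i=1+\gamma_it\quad(2\le i\le s).
\]
Then $d=d(t)$ is a quadratic polynomial. We choose the slopes as follows. Let $\beta$ be large, and take $\beta'\in\{\beta,\beta+1\}$ with $u_0\beta'\ne v_0\beta$. Take distinct $\gamma_1,\dots,\gamma_s$ among $c\beta+1,\dots,c\beta+s+2$ with $d(-1/\gamma_i)\ne0$. As $\beta$ is large, the ratio of any two of $c\beta,c\beta',\gamma_1,\dots,\gamma_s$ is less than $n/(n-1)$.

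Let $\phi_1,\phi_2\in\bZ[t]$ be coprime in $\bQ[t]$, with coprime values at $0$. They generate an ideal of $\bZ[t]$ containing an integer $\rho\neq 0$, and therefore their values are coprime at every multiple of $\rho$. So for all sufficiently divisible $t>0$ the numbers $6,d,p,a_2,\dots,a_s$ are pairwise coprime, and $\gcd(u,v)=\gcd(p-1,a_i)=1$. For such $t$, let $g_1$ be the curve \eqref{eq:curve} and put
\[
F_t=\fe\oplus g_1\oplus G .
\]
Lemmas \ref{lem:coprime} and \ref{lem:raise} give $H(F_t)\cong\bZ^2\otimes\bZ^{k/2}\cong\bZ^k$. The weights of $g_1\oplus G$ are asymptotic to $1/(c\beta't)$, $1/(c\beta t)$ and $1/(\gamma_it)$, so the sequence is balanced.

To compute the signature, let $C_1(t)=C_{g_1}$ and $C_i(t)=\left(\begin{smallmatrix}p&1\\0&a_i\end{smallmatrix}\right)$ for $i\ge2$. These matrices are invertible for all real $t\ge0$. For every integer $t\ge0$, let $\mathcal S_i(t)$ be the multiset obtained from $C_i(t)$ by the rule in Lemma \ref{lem:spec}, and define
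\[
\Xi(t)=\sum_{\alpha_0\in\Sp(\fe)}\ \sum_{\alpha_1\in\mathcal S_1(t)}\cdots\sum_{\alpha_s\in\mathcal S_s(t)}\sgn\sin\pi(\alpha_0+\dots+\alpha_s).
\]
By \eqref{eq:sign}, $\Xi(t)=\tau(F_t)$ for sufficiently divisible $t>0$. For $i\ge2$ the matrix $C_i(0)$ is unimodular, so $\mathcal S_i(0)=\{1\}$. Hence $\Xi(0)$ is $(-1)^{s-1}$ times $8\Phi$ of the initial curve, and $\Xi(0)\equiv8b\pmod{8N}$.

On the other hand, $\Xi$ is an integer combination of functions $\#(C_J(t)\Pi\cap\bZ^{2|J|})$. Here $J\subset\{1,\dots,s\}$, the matrix $C_J$ is block diagonal with blocks $C_i$ $(i\in J)$, and
\[
\Pi=\Bigl\{X\in(0,1)^{2|J|}\Bigm| z<\sum X_j<z+1\Bigr\}\quad\text{for some }z\in\tfrac16\bZ .
\]
The indicator function of $\Pi$ is an integer combination of indicator functions of closed rational polytopes. We may take them to be full-dimensional, because a lower-dimensional polytope $K$ is the intersection of two polytopes $K\pm[0,1]w$ of one dimension more whose union is convex. By Theorem \ref{thm:qpoly}, $\Xi$ is a quasi-polynomial on $\bZ_{\ge0}$. In particular $\Xi(t)\equiv\Xi(0)\pmod{8N}$ for sufficiently divisible $t$, as required.

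For $k=0$ we follow \cite{LST} in starting from Brieskorn's examples. Replace $\fe\oplus g_1$ by
\[
\fq\oplus\bigl(w_1^{2+\beta_1t}+w_2^{3+\beta_2t}+w_3^{6j-1+\beta_3t}\bigr).
\]
Choose the slopes $\beta_i,\gamma_i$ with ratios close to $1$, and so that these three exponents and $p,a_2,\dots,a_s$ are pairwise non-proportional polynomials in $t$. For sufficiently divisible $t$ their values are pairwise coprime, and $H(F_t)=0$. The spectrum of $w^e$ is $\{X\in(0,1)\mid eX\in\bZ\}$, so the argument above applies. It gives $\Xi(0)=\pm\tau(w_1^2+w_2^3+w_3^{6j-1})=\pm8j$ by \cite{Bri66}, with a sign independent of $j$. Now choose $j\geq1$ in the appropriate class modulo $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (3) implies (1). On a closed Sasakian $(2n-1)$-manifold, $b_j$ is even for odd $j\le n-1$ \cite{Fjt66,BlG67}, so (1) implies (2). Assume (2). By Propositions \ref{prop:types}, \ref{prop:odd} and \ref{prop:even}, $M$ is the link of all members of a balanced sequence. Corollary \ref{cor:balanced} gives (3).
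\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:seven}]
All homotopy $7$-spheres lie in $bP_8$, so existence follows from Theorem \ref{thm:main}. Conversely, let $M$ be Sasakian. Then $k=b_3(M)$ is even. Also $M$ has a quasi-regular Sasakian structure \cite{BG08}, whose quotient is a K\"ahler orbifold $X$ of complex dimension $3$. Since $b_2(M)=0$, the Gysin sequence gives $b_2(X)=1$. By duality, $H^4(X;\bR)$ is spanned by the square of the K\"ahler class, which pulls back to zero on $M$. As $p_1(M)$ is pulled back from $X$ and $H^4(M;\bZ)$ is torsion-free, the spin class $\frac12p_1(M)$ vanishes. A $2$-connected $7$-manifold with torsion-free homology is determined by $(H^4,\frac12p_1)$ up to connected sum with a homotopy sphere \cite{Wil72,CN19}. Hence $M\cong\Sigma\#M_k$.
\end{proof}

\subsection{Counting lattice points}
It remains to prove Theorem \ref{thm:qpoly}. We follow Barvinok's method of signed decompositions of normal cones \cite{Bar08}, working over the Euclidean ring $R=\bQ[t]$. The point is to find one decomposition that is valid for all $t>0$ at once.

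For a free $R$-module $V$, let $\cB(V)$ be the simplicial complex whose simplices are the subsets of bases of $V$. The following lemma is due to Maazen \cite{Maa79}. We include the short proof.

\begin{lem}\label{lem:maazen}
The reduced homology of $\cB(V)$ vanishes in degrees at most $\operatorname{rk}V-2$.
\end{lem}

\begin{proof}
Let $\sigma$ be a subset of a basis with $\operatorname{rk}V-k$ elements, and let $\cB_\sigma$ be its link. We show by induction on $k$ that every reduced cycle $z$ in $\cB_\sigma$ of dimension at most $k-2$ is a boundary. There is nothing to prove for $k=0$. For $k>0$, complete $\sigma$ to a basis, let $e$ be one of the new vectors, and let $\phi\colon V\to R$ be its coordinate function. If $\phi$ vanishes on all vertices of $z$, then $z$ bounds the cone with apex $e$.

Otherwise choose a vertex $v$ of $z$ with $\deg\phi(v)$ maximal. Write $z=v*z'+z''$, where $z'$ and $z''$ do not involve $v$. Then $z'$ is a cycle in $\cB_{\sigma\cup\{v\}}$, so $z'=\partial c$ there by induction. Replace each vertex $w$ of $c$ that does not occur in $z'$ by $w-\lambda v$, with $\lambda\in R$ chosen so that $\deg\phi(w-\lambda v)<\deg\phi(v)$. This is a simplicial operation in $\cB_{\sigma\cup\{v\}}$, and it keeps $\partial c=z'$. Now $z+\partial(v*c)=z''+c$ does not involve $v$, and its new vertices have smaller degree. After finitely many such steps we are in the first case.
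\end{proof}

\begin{lem}\label{lem:decomp}
Suppose that $v_1,\dots,v_m\in R^m$ have linearly independent values at every real $t>0$. Then there are finitely many bases $b^j$ of $R^m$ and integers $n_j$ such that, for every real $t>0$,
\[
\one_{\cone(v_1(t),\dots,v_m(t))}=\sum_jn_j\one_{\cone(b^j(t))}\quad\text{almost everywhere.}
\]
\end{lem}

\begin{proof}
For $w_1,\dots,w_k\in R^m$ with independent values at $t$, let $[w_1,\dots,w_k]_t$ be the oriented cone spanned by these values. We regard it as a polyhedral chain, so that chains with a common subdivision are identified. A basis of $R^m$ has constant nonzero determinant. Hence $[\,\cdot\,]_t$ is defined on the reduced chain complex of $\cB(R^m)$, and with the appropriate sign convention it commutes with $\partial$.

For $J\subset\{1,\dots,m\}$ let $v_J=(v_j)_{j\in J}$, and let $V_J$ be the saturation of its span in $R^m$. This is a direct summand of rank $|J|$. For $t>0$ its values span the same space $V_J(t)\subset\bR^m$ as the vectors $v_j(t)$, $j\in J$. By induction on $|J|$ we construct chains $c_J$ in $\cB(V_J)$ with
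\[
\partial c_J=\sum_{j\in J}\pm c_{J\setminus\{j\}},\qquad [c_J]_t=[v_J]_t\quad\text{for all }t>0,
\]
where the signs are those of the simplicial boundary. Let $c_\emptyset$ be the empty simplex.

For $J\ne\emptyset$, the chain $\sum\pm c_{J\setminus\{j\}}$ is a reduced cycle of dimension $|J|-2$ in $\cB(V_J)$. By Lemma \ref{lem:maazen} it equals $\partial c$ for some $c$. Then $[c]_t-[v_J]_t$ is a top-dimensional chain in $V_J(t)$ with zero boundary. So it is an integer multiple $e(t)$ of the whole space, which we orient by a fixed basis $b_1,\dots,b_{|J|}$ of $V_J$. The integer $e(t)$ is a signed sum of normalized solid angles of simplicial cones, none of which degenerates for $t>0$. Hence it is continuous in $t$, and so equal to a constant $e$. The chain
\[
o=\sum_{\varsigma\in\{\pm1\}^{|J|}}\varsigma_1\cdots\varsigma_{|J|}\,(\varsigma_1b_1,\dots,\varsigma_{|J|}b_{|J|})
\]
is a cycle in $\cB(V_J)$ with $[o]_t=V_J(t)$. Thus $c_J=c-eo$ has both properties.

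The lemma is the case $J=\{1,\dots,m\}$, since the orientations of the cones involved do not depend on $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qpoly}]
We recall some facts from \cite{Bar08}. There is a valuation $\cG$ from rational polyhedra in $\bR^m$ to meromorphic functions of $\xi\in\bC^m$ which vanishes on polyhedra containing a line, and which equals $\sum_{x\in K\cap\bZ^m}e^{\langle\xi,x\rangle}$ whenever this sum converges on an open set. Brion's formula says that, for a rational polytope $K$,
\[
\cG(K)=\sum_{p}\cG(p+\mathcal N_p^\vee),
\]
where $p$ runs over the vertices and $\mathcal N_p$ is the inner normal cone at $p$. Duality of cones preserves linear relations among indicator functions, and the dual of a lower-dimensional cone contains a line. So $\mathcal N\mapsto\cG(p+\mathcal N^\vee)$ respects all linear relations among rational cones that hold almost everywhere.

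Let $a$ be a vertex of $\Pi$. For $t>0$, the normal cone of $C(t)\Pi$ at $C(t)a$ is the image of the normal cone of $\Pi$ at $a$ under $\pm\operatorname{adj}(C(t))^{\mathsf T}$, with a sign independent of $t$. Triangulate the latter cone and apply Lemma \ref{lem:decomp}. We obtain bases $b^{a,j}$ of $R^m$ and integers $n_{a,j}$ such that
\[
\varphi_{a,t}:=\sum_jn_{a,j}\one_{\cone(b^{a,j}(t))}
\]
is almost everywhere the indicator function of the normal cone at $C(t)a$, for every $t>0$. Brion's formula now gives
\begin{equation}\label{eq:brion}
\cG(C(t)\Pi)=\sum_{a,j}n_{a,j}\,\cG\bigl(C(t)a+\cone(b^{a,j}(t))^\vee\bigr)
\end{equation}
for all integers $t>0$.

This formula also holds at $t=0$. Indeed, $\varphi_{a,t}\to\varphi_{a,0}$ locally in measure as $t\to0$. For a general linear form, any minimizing vertex of $C(t)\Pi$ tends to the minimizing vertex of $C(0)\Pi$. Hence, for each point $p$, the sum of $\varphi_{a,0}$ over all $a$ with $C(0)a=p$ is almost everywhere the indicator function of the normal cone of $C(0)\Pi$ at $p$ if $p$ is a vertex, and zero otherwise.

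Consider one term of \eqref{eq:brion}. Rescale the vectors of $b^{a,j}$ by positive integers so that they are the rows of a matrix $U(t)$ over $\bZ[t]$. Then $\rho=|\det U(t)|$ is a positive constant, and $U(t)^{-1}$ has polynomial entries. The lattice $U(t)\bZ^m$ contains $\rho\bZ^m$, so it depends only on $t$ modulo $\rho$. The integral points $x$ of the cone are those with $U(t)x\ge y(t):=\lceil U(t)C(t)a\rceil$ in each coordinate.

Restrict $t\geq 0$ to a residue class modulo a sufficiently divisible integer. Then $y(t)$ is a polynomial, and it is constant modulo $\rho$. So the set $\Omega$ of vectors $w\in\{0,\dots,\rho-1\}^m$ with $y(t)+w\in U(t)\bZ^m$ is independent of $t$. With $\mathbf e_i$ the standard basis, our term is
\[
\frac{\sum_{w\in\Omega}\exp\langle\xi,U(t)^{-1}(y(t)+w)\rangle}{\prod_{i=1}^m\bigl(1-\exp\langle\xi,\rho\,U(t)^{-1}\mathbf e_i\rangle\bigr)} .
\]

Let $t_0\ge0$ lie in the residue class. Choose $\xi\in\bQ^m$ such that all the numbers $\langle\xi,U(t_0)^{-1}\mathbf e_i\rangle$, for all terms, are nonzero. Evaluate \eqref{eq:brion} at $z\xi$ and take the constant term of the Laurent expansion in $z$. We get a rational function of $t$, regular at $t_0$, which equals $\#(C(t)\Pi\cap\bZ^m)$ at $t_0$ and at all but finitely many points of the class. A rational function in $\bQ(t)$ with integer values at infinitely many integers is a polynomial. This polynomial is determined by its values for large $t$, so it does not depend on $t_0$.
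\end{proof}

\section{Dimension of the moduli spaces}\label{s:moduli}

By a \emph{family of complex dimension $j$} we mean a smooth family of Sasaki-Einstein metrics, parametrized by a ball in $\bC^j$, in which each isometry class occurs only finitely many times. The next statement is a variant of the moduli count in \cite{BGK05}.

\begin{prop}\label{prop:family}
Let $F=x_0^{e_0}+\dots+x_l^{e_l}+g$ be as in Theorem \ref{thm:kstab}. Let $\phi_1,\dots,\phi_j\in\bC[z_1,\dots,z_m]$ be homogeneous of degree $1$ and linearly independent in the Jacobian algebra of $g$. Then $L(F)$ carries a family of complex dimension $j$.
\end{prop}

\begin{proof}
Put $F_\lambda=F+\sum\lambda_i\phi_i$. On a Zariski open neighborhood of $\lambda=0$, the singularity $Y_\lambda=(F_\lambda=0)$ is isolated and the $\phi_i$ are independent in the Jacobian algebra of $F_\lambda$. The links are all diffeomorphic to $L(F)$. They are Sasaki-Einstein because \eqref{eq:criterion} involves only the weights.

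The transverse K\"ahler-Einstein metrics can be chosen invariant under $\prod\bZ/e_i$. They then come from the orbifolds $(\bP,B+\Delta)$ in the proof of Theorem \ref{thm:kstab}. These have $\delta>1$, and hence no nonzero holomorphic vector fields. By the implicit function theorem the metrics vary smoothly with $\lambda$.

Suppose that two of the links are isometric. Their cones are not flat, so they have irreducible holonomy \cite{Gal79}, equal to $SU(n)$ or $Sp(n/2)$. In the first case the parallel complex structure is unique up to sign. In the second case the parallel complex structures form a $2$-sphere, on which the isometry group of the link acts transitively \cite{BG08}. In both cases we obtain a graded isomorphism from one $Y_\lambda$ to the other or to its complex conjugate. It extends to a graded automorphism of $\bC^{n+1}$.

The tangent space at $F_\lambda$ to an orbit of the group of graded automorphisms is the degree $1$ part of the Jacobian ideal. It meets the span of the $\phi_i$ only in $0$. So each orbit meets our parameter space in a zero-dimensional algebraic set, which is finite.
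\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
If $n\ge7$, then $s\ge3$ in both constructions of Section \ref{s:infinite}. So the polynomials with link $M$ contain the two summands $y_2^p+y_2z_2^{a_2}$ and $y_3^p+y_3z_3^{a_3}$, with the same $p$, and $p\to\infty$ along the sequence. The monomials $1,y,\dots,y^{p-1}$ are linearly independent in $\bC[y,z]/(py^{p-1}+z^a,yz^{a-1})$, and the Jacobian algebra of a sum is the tensor product of those of the summands. Proposition \ref{prop:family} therefore applies to the monomials $y_2^iy_3^{p-i}$, $1\le i\le p-1$. It gives a family of complex dimension $p-1$.

For the Kervaire $9$-sphere, let $c$ be large and even, and put
\[
F=\fq\oplus g\oplus z^a\oplus w^b,\qquad g=xy(x^{11c}+y^{10c}).
\]
The curve $g$ has $d=110c+21$ and $c+2$ branches. We choose $a$ and $b$ between $10c$ and $11c$, with $a\equiv3\pmod8$ a prime and $b$ twice a prime, such that $a,b,d$ are pairwise coprime. This is possible because $d$ is odd and has at most one prime factor larger than $5c$. The sequence is balanced, since $11/10<5/4$.

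By Lemma \ref{lem:coprime}, $H(F)\cong H(g)\otimes\bZ/a\otimes\bZ/b=0$, so $L(F)$ is a homotopy $9$-sphere. The number $|\det(1+h_F)|$ is the order of
\[
H(F\oplus\zeta^2)\cong H(g)\otimes H(z^a)\otimes H(w^b+\zeta^2)\cong(\bZ/a)^{c+1},
\]
and $a^{c+1}\equiv3\pmod8$. By Levine's criterion, which says that the Kervaire invariant is $1$ exactly when $\det(1+h_F)\equiv\pm3\pmod 8$ (see \cite[Section 8]{Mil68}), $L(F)$ is the Kervaire sphere.

The degree $1$ part of the Jacobian ideal of $g$ is spanned by $xg_x$ and $yg_y$, hence by the two monomials of $g$. So Proposition \ref{prop:family} applies to the $c-1$ monomials $x^{11i+1}y^{10(c-i)+1}$ with $1\le i\le c-1$.
\end{proof}

\begin{rem}
For $n=5,6$ the constructions of Section \ref{s:infinite} contain only one curve of the form $y^p+yz^a$. We do not know whether Theorem \ref{thm:moduli} holds in these two dimensions for all manifolds with $b_{n-1}>0$.
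\end{rem}

\end{document}
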